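\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\oo}{\mathfrak o}
\newcommand{\J}{\mathbf J}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\D}{\mathcal D}
\newcommand{\w}{\mathsf w}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PU}{\operatorname{PU}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
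\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\RTF}{\operatorname{RTF}}
\newcommand{\KTF}{\operatorname{KTF}}
\newcommand{\rprod}{\sideset{}{'}\prod}

\begin{document}
\title[Periods in rank one]{Periods on spherical varieties of rank one:\\ the global comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sakellaridis derived Waldspurger's formula from a comparison between the relative trace formula of $T\backslash\PGL_2$ and the Kuznetsov formula. We extend the comparison and the formula to affine homogeneous spherical varieties of rank one over a number field, including every form with a rational point of $\Spin_9\backslash F_4$, $\SL_3\backslash G_2$ and $G_2\backslash\Spin_7$. The squared period is an Euler product of local Plancherel densities, as Sakellaridis and Venkatesh conjectured. We determine the constant, and we impose no local conditions on the representations.
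\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction.}

\subsection{Waldspurger's formula and the period conjecture}
Let $T$ be a nonsplit torus in an inner form $G$ of $\PGL_2$. Waldspurger \cite{Wa} factored the squared $T$-period of a cusp form as an Euler product. For the trivial character of $T$, Sakellaridis \cite[Theorems 1.4.1 and 7.4.1]{Sa} deduced this from a comparison with the Kuznetsov formula, in the shape
\begin{equation}\label{source}
\mathcal J_\pi=\frac12\rprod_v J_{\pi_v}.
\end{equation}
Here $\mathcal J_\pi$ is the contribution of $\pi$ to the relative trace formula of $X=T\backslash G$, and the $J_{\pi_v}$ are the densities in the Plancherel formula for $L^2(X_v)$.

Sakellaridis and Venkatesh \cite[Conjecture 17.4.1]{SV} predict such an identity for a large class of spherical varieties, up to an unspecified rational factor. In \cite{Sa2}, Sakellaridis constructed the local transfer for the split varieties of rank one, and proposed a global comparison as a uniform route to their period formulas. We prove these period formulas, for nonsplit forms as well.

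\subsection{The varieties}
Up to isogeny and finite quotients, the affine homogeneous spherical varieties with dual group $\SL_2$ or $\PGL_2$ are the group case $\SO_3\backslash\SO_4$ and the following \cite[\S1.2]{Sa2}. We write $M$ for the stabilizer of a generic point of $X\times X$.
{\small
\[
\begin{array}{|l|c|c|c|c|c|}\hline
 & X=H\backslash G & M&\tau(M)&(r,d)&L_X(\pi)\\ \hline
A_1&\GL_1\backslash\PGL_2&1&1&(2,2)&L(\frac12,\pi)L(\frac12,\pi\otimes\eta)\\
A_n,\ n\ge2&\GL_n\backslash\PGL_{n+1}&\GL_{n-1}&2&(n+1,2)&L(\frac n2,\pi)L(\frac n2,\pi\otimes\eta)\\
B_n,\ n\ge2&\SO_{2n}\backslash\SO_{2n+1}&\SO_{2n-1}&2&(2,2n)&L(n-\frac12,\pi)L(\frac12,\pi\otimes\eta)\\
C_n,\ n\ge3&\Sp_2\times\Sp_{2n-2}\backslash\Sp_{2n}&\Sp_2\times\Sp_{2n-4}&1&(n,4)&L(n-\frac12,\pi)L(n-\frac32,\pi)\\
F_4&\Spin_9\backslash F_4&\Spin_7&1&(3,8)&L(\frac{11}2,\pi)L(\frac52,\pi)\\
G_2&\SL_3\backslash G_2&\SL_2&1&(2,6)&L(\frac52,\pi)L(\frac12,\pi\otimes\eta)\\ \hline
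D_n,\ n\ge3&\SO_{2n-1}\backslash\SO_{2n}&\SO_{2n-2}&2&&L(n-1,\pi,\Ad\otimes\eta)\\
B_3''&G_2\backslash\Spin_7&\SL_3&1&&L(3,\pi,\Ad)\\ \hline
\end{array}
\]}

Throughout, $(G,X)$ is a form of one of these pairs over a number field $k$, with $X(k)\ne\emptyset$. We assume:
\begin{equation}\label{hyp}
\text{in types $A_n$ ($n\geq1$), $B_2$ and $C_n$, the group $H$ is not split over $k$.}
\end{equation}
In particular the groups of type $A_n$ are unitary. The number $\tau(M)$ is the Tamagawa number of the forms of $M$ that occur. The quadratic character $\eta$ belongs to the field defining the unitary group in type $A_n$, to the discriminant of the tangent space of $X$ in types $B_n$ and $G_2$, and to the discriminant of the ambient quadratic space in type $D_n$. Otherwise $\eta=1$.

The first six rows form the \emph{first family}. For them $G^*=\GL_2$, and all representations of $G^*$ have central character $\omega=\eta^r$. This character is trivial except in type $A_n$ with $n$ even. For the \emph{second family} $G^*=\SL_2$. For a cuspidal $\pi$, let $|S_\pi|$ be the order of the centralizer of its parameter in the dual group of $X$. Concretely, it is $2$ in the first family. In the second it is the number of characters fixing a cuspidal representation of $\GL_2$ that lies over $\pi$.

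\subsection{The period formula}
The $H$-periods of automorphic forms are encoded by their pairings with the series
\[
\Sigma\Phi(g)=\sum_{x\in X(k)}\Phi(xg),\qquad \Phi\in C_c^\infty(X(\A)).
\]
Only the restriction of $\Phi$ to the open and closed set $X(k)G(\A)$ matters here.

At almost every place, $G_v$ has a family $I(z_v)$, $z_v\in\CC^\times$, of degenerate principal series attached to $X$ (\S\ref{ssunr}). A \emph{parameter} is a collection $z=(z_v)$, given for almost all $v$. Let $L^2_z$ be the closed span of the irreducible subrepresentations of $L^2([G])$ that have the Hecke eigenvalues of $I(z_v)$ almost everywhere, and let $\pr_z$ be the projection onto it.

For a cuspidal, $\psi$-generic representation $\pi$ of $G^*$, write $\pi\mapsto z$ if almost everywhere
\begin{itemize}
\item in the first family, $\pi_v$ has Satake parameters $z_v,\ \omega(\varpi_v)z_v^{-1}$;
\item in the second, $\Ad\pi_v$ has Satake parameters $1,\ \eta(\varpi_v)z_v^{\pm1}$.
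\end{itemize}
Parameters giving the same Hecke eigenvalues almost everywhere are identified. This is the lift along ${}^LG_X\times\SL_2\to{}^LG$. Call $z$ \emph{exceptional} if $z_v\in q_v^{\Z/2}$ for almost all $v$ with $\eta_v=1$. The parameter of the trivial representation is an example.

\begin{theorem}\label{main}
Assume \eqref{hyp}. For every place $v$ and every $\psi_v$-generic irreducible unitary representation $\pi_v$ of $G^*_v$ there is an explicit $G_v$-invariant sesquilinear form $J_{\pi_v}$ on $C_c^\infty(X_v)$, with the following properties.
\begin{enumerate}
\item The $J_{\pi_v}$ are the densities of a direct integral decomposition $L^2(X_v)=\int^\oplus\mathcal H_{\pi_v}\,d\mu(\pi_v)$, where $\mu$ is the Plancherel measure of $G_v^*$.
\item Let $z$ be the parameter of a cuspidal representation of $G^*$, and let $\Phi=\otimes_v\Phi_v$ be supported in $X(k)G(\A)$. Then, with Tamagawa measures,
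\begin{equation}\label{formula}
\|\pr_z\Sigma\Phi\|^2=\tau(M)\sum_{\pi\mapsto z}\frac1{|S_\pi|}\rprod_vJ_{\pi_v}(\Phi_v,\Phi_v).
\end{equation}
Almost every Euler factor equals $\Delta_vL_X(\pi_v)/L(1,\pi_v,\Ad)$, with the abelian factor $\Delta_v$ of \eqref{unr} or \eqref{unr2}. The sum has one term, unless $\omega\neq1$; then it runs over the set $\{\pi,\pi\otimes\eta\}$.
\item An irreducible subrepresentation of $L^2([G])$ that is not orthogonal to all $\Sigma\Phi$ lies in some $L^2_z$, where $z$ is either as in (2) or exceptional.
\end{enumerate}
\end{theorem}

The case $A_1$ is \eqref{source}. For the quasi-split $\PU_3$ the series $\Sigma\Phi$ need not be square-integrable, and $\pr_z\Sigma\Phi$ is defined in \S\ref{ssresults}. The local factors at nontempered $\pi_v$ are given by the same convergent integrals as at tempered ones.

Hypothesis \eqref{hyp} removes no periods of cusp forms except Hecke's, which are covered by \cite{Sa}. In the other excluded cases the periods of all cusp forms vanish \cite{FJ,AGR}; we do not treat their divergent trace formulas. We also do not compute the contributions of exceptional parameters, or identify $\mathcal H_{\pi_v}$ with members of Arthur packets at ramified places. Unlike \cite{Sa}, we work only over number fields.

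\subsection{The comparison}
In the first family, $X$ is the variety of primitive idempotents in a Jordan algebra. The Fourier transforms of its orbital integrals come from a tensor product of two principal series of $\GL_2$. The geometric side of the relative trace formula is therefore a Fourier coefficient of a product of two Eisenstein series. Unfolding one factor turns this into a Kuznetsov formula with a non-standard test function.

For $T\backslash\PGL_2$, the singular terms are determined by the germs of regular orbital integrals. In general there are further nilpotent orbits, and we do not try to match them. We first compare the two formulas for functions with regular support at one place. We then remove this restriction, by showing that an invariant distribution on the singular fibers has no spectral atoms at non-exceptional points.

\subsection{Relation to other methods}
The closest earlier result is that of Gan and Wan \cite{GW}. They prove the period formula for the hyperboloids, types $B_n$ and $D_n$, by the classical theta correspondence, with $\mathrm{Mp}_2$ in place of $\PGL_2$ in type $B_n$. Our Section \ref{sec:second} adds little to their work beyond $B_3''$. Mao and Rallis \cite{MR} had earlier used dual pairs to compare relative trace formulas with the Kuznetsov formula. The $\SL_3$-periods on $G_2$ were studied in \cite{RS,GGu}.

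For the definite $F_4$ over $\mathbb Q$, Shan \cite{Sh} showed that the $\Spin_9$-period of a suitable theta lift is $L^S(\frac52,\pi)L^S(\frac{11}2,\pi)$, by means of the Rankin--Selberg integral that also appears below. Formula \eqref{formula} concerns vectors of norm one, so it requires in addition the information of an inner product formula. To our knowledge it is new in types $A_n$ ($n\ge2$), $C_n$, $F_4$, $G_2$ and $B_3''$.

The local results of Section \ref{sec:local} are tools, and many cases of them are known. For Plancherel decompositions see \cite{GG,GW,FL}. For the fundamental lemma in the split case see Li \cite{Li}, and the work on $F_4$ quoted there. The representation that we use is the restriction to $\GL_2$ of the $L^2$-model of the minimal representation of the conformal group \cite{DS,HKM}, and \eqref{weyl} is a version of the Fourier transform on a cone, cf.\ \cite{GK}. We give proofs because we need all forms over all local fields. The use of a Fourier coefficient of a product of two series goes back to \cite{GZ}. The separation of spectra by measures on Satake parameters follows \cite{Sa}.

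\subsection{Notation}
We fix a nontrivial character $\psi$ of $\A/k$, and use self-dual additive measures and $d^\times t=dt/|t|$. Groups carry the measures of rational volume forms, and $[G]=G(k)\backslash G(\A)$. In a product $\prod'$, the factors outside a large finite set are replaced by the corresponding partial $L$-values. In $\GL_2$ we write
\[
n(b)=\begin{pmatrix}1&b\\&1\end{pmatrix},\qquad a(y)=\begin{pmatrix}y&\\&1\end{pmatrix},\qquad \w=\begin{pmatrix}&-1\\1&\end{pmatrix},\qquad N=\{n(b)\}.
\]
Over a local field $F$, always of characteristic zero, we denote a variety and its set of points by the same letter. Until Section \ref{sec:second}, $X$ belongs to the first family.

\part{The comparison}

\section{Generalities.}

\subsection{Peirce coordinates}
The forms of $X$ with a rational point are described by reduced central simple Jordan algebras $\J$, of degree $r$ and Peirce constant $d$ \cite{Ja}. For $r=2$ we have $\J=F\oplus V$, with $V$ a quadratic space of dimension $d+1$. In type $G_2$, $V$ is similar to the space of octonions of trace zero. For $r\geq3$, $\J$ consists of the $r\times r$ matrices over a composition algebra of dimension $d$ that are self-adjoint for a diagonal Hermitian form. The group $G$ acts by automorphisms.

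Let $\tr$ and $\det$ be the generic trace and norm, let $\langle x,y\rangle=\tr(x\circ y)$, and let $C$ be the cone of elements of rank one. Put
\[
X=\{x\in C:\tr x=1\},\qquad X_\emptyset=\{x\in C:\tr x=0\}.
\]
The invariant of a pair $(x,e)\in X\times X$ is $\xi=\langle x,e\rangle$. The pair is \emph{regular} if $\xi\ne0,1$. We set
\[
m_0=\frac d2,\quad m_1=(r-1)m_0,\quad m=m_0+m_1,\quad s_1=\frac{m-1}2,\quad s_2=\frac{m_1-m_0+1}2,
\]
and $\chi_0=\eta|\cdot|^{m_0}$, $\chi_1=\chi_0^{r-1}$.

A point $e\in X$ gives the Peirce decomposition $\J=Fe\oplus W_e\oplus\J_0$, with $\dim W_e=2m_1$. For $w\in W_e$ write $w^2=Q(w)e+w^\flat$, with $w^\flat\in\J_0$. Then $Q(w)=\frac12\langle w,w\rangle=\tr w^\flat$. We use the following standard facts. The identities among them can be checked on the Euclidean real form \cite{FK}.

\begin{enumerate}
\item[(J1)] The points of $C$ with $t=\langle x,e\rangle\ne0$ are $x=t(e+w+w^\flat)$, $w\in W_e$. We call this the chart at $e$. The charts cover $C$, because $X(F)$ spans $\J$.
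\item[(J2)] The points of $C$ with $s=\langle x,1-e\rangle\neq0$ are $x=s(e'+w+Q(w)e)$, where $e'\in X\cap\J_0$ and $w\in W_{ee'}:=W_e\cap W_{e'}$. The space $W_{ee'}$ has dimension $d$ and discriminant character $\eta$.
\item[(J3)] Let $Z=Z_1e+Z'+Z_0$, with $Z_0$ invertible in $\J_0$. The form $Q_{Z_0}(w)=\langle w^\flat,Z_0\rangle$ has determinant $(\det Z_0)^d$ relative to $Q$. The critical value of $w\mapsto\langle e+w+w^\flat,Z\rangle$ is $\det Z/\det Z_0$.
\item[(J4)] For $Z$ invertible and $y\in C$, we have $\det(Z+y)=\det Z\cdot(1+\langle Z^{-1},y\rangle)$.
\item[(J5)] Over a local field, the measures $|t|^md^\times t\,dw$ on the charts glue to a measure $\nu$ on $C$. Here $dw$ is self-dual for $\psi(\langle\ ,\ \rangle)$. The structure group of $\J$ is transitive on $C(F)$ and multiplies $\nu$ by a character.
\end{enumerate}

Define $dx$ on $X$ by $d\nu(\lambda x)=|\lambda|^md^\times\lambda\,dx$. In the chart at $e$ it equals $|1+Q(w)|^{-m}dw$. Globally these are local factors of the Tamagawa measure.

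\subsection{Weil indices}
From now until Section \ref{sec:global}, $F$ is a local field; \eqref{hyp} is not assumed over $F$. Let $\gamma$ denote the Weil index \cite{We1}. An even-dimensional form $Q'$ with discriminant character $\eta'$ satisfies $\gamma(tQ')=\eta'(t)\gamma(Q')$. It follows that
\begin{equation}\label{index}
\gamma(tQ_{Z_0})=\gamma(Q)\,\eta(t)^{r-1}\eta(\det Z_0).
\end{equation}
Indeed, for generic $Z_0$, completing squares writes $Q_{Z_0}$ as a sum of $r-1$ multiples of the form on $W_{ee'}$, and the product of the multipliers is a constant times $\det Z_0$.

There is a locally constant, $G$-invariant function $\kappa$ on $C$ such that, in the chart at every $e$,
\begin{equation}\label{kappa}
\kappa(t(e+w+w^\flat))=\omega(t)\,\gamma(Q|_{W_e})^{-1}.
\end{equation}
If $r=2$ or $\eta=1$, the right side is a constant independent of $e$. Otherwise $\J$ comes from a Hermitian space $(V,h)$, and $e=vv^*/h(v,v)$. The Hermitian determinant of $W_e$ is then $h(v,v)^{-r}\det h$, so a constant multiple of $\lambda vv^*\mapsto\omega(\lambda)$ satisfies \eqref{kappa}. Note that $\kappa^2=\eta(-1)^{r-1}$.

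\subsection{Fourier transforms}
Let $\sigma(\chi)$ be the space of smooth functions on $F^2\smallsetminus0$ that are homogeneous of degree $\chi^{-1}$. We write $f(\alpha)=f(1,\alpha)$ and $f(\infty)=f(0,1)$. Fix $a_0$ with $\psi(a_0)\ne1$, and put
\[
\int^*f(a)\psi(-a)\,da=\frac1{1-\psi(a_0)}\int\big(f(a)-f(a+a_0)\big)\psi(-a)\,da .
\]
This converges for $f\in\sigma(\chi_i)$. It is the value at $1$ of the Fourier transform of the distribution $f$, that is, the Jacquet integral.

Let $\V=\sigma(\chi_0)\hat\otimes\sigma(\chi_1)$, with the action $(gu)(v_0,v_1)=|\det g|^{m/2}u(v_0g,v_1g)$. It has central character $\omega$. Put
\[
\Lambda(u)=\int^*u(\alpha,\infty)\psi(-\alpha)\,d\alpha,\qquad \W_u(g)=\Lambda(gu).
\]
Let $p_u(t,s)$ be the Fourier transform of $u(\alpha,\beta)$ against $\psi(-\alpha t-\beta s)$. It is a smooth function on $F^\times\times F^\times$. We set $f_u(\xi)=p_u(\xi,1-\xi)$.

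If $F$ is $p$-adic, $f_u$ determines the image of $u$ in the twisted Jacquet module $\V_{N,\psi}$. To see this, note that $u\mapsto p_u$ is injective, because the elements of $\sigma(\chi_i)$ tend to $0$ as $\alpha\to\infty$. The element $n(b)$ multiplies $p_u$ by $\psi(b(t+s))$. If $f_u=0$, smoothness under the torus makes $p_u$ vanish for $t+s$ near $1$, and so $u$ has image zero.

For $\phi\in L^1(C)$ put $\hat\phi(Z)=\int\phi(x)\psi(\langle x,Z\rangle)\,d\nu(x)$, and
\[
R_e\phi(\alpha,\beta)=\hat\phi(\alpha e+\beta(1-e)).
\]
Let $\D=C_c^\infty(F^\times X)$. Let $\mathcal K$ be the distribution $\mathcal K(b)=\int\chi_0(t)\psi(tb)\,d^\times t$, which is homogeneous of degree $\chi_0^{-1}$.

\begin{lemma}\label{gauss}
\begin{enumerate}
\item For $\phi\in\D$, the function $R_e\phi$ belongs to $\V$ and depends smoothly on $e$. Moreover $\phi(e)=\kappa(e)\Lambda(R_e\phi)$.
\item For $\phi\in C_c^\infty(C)$, the function $b\mapsto\hat\phi(bx)$ belongs to $\sigma(\chi_0)$ and depends smoothly on $x\in C$.
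\item On the open subset of $\J$ where $\det$ is submersive, the Fourier transform of $\kappa\nu$ is $\mathcal K\circ\det$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a form $Q'$ of dimension $2l$ and discriminant character $\eta'$, Weil's formula reads
\[
\int\varphi(w)\psi(\beta Q'(w))\,dw=\gamma(Q')\eta'(\beta)|\beta|^{-l}\int\hat\varphi(w)\psi(-Q'(w)/\beta)\,dw.
\]
So the left side lies in $\sigma(\eta'|\cdot|^l)$, and its value at $\infty$ is $\gamma(Q')\varphi(0)$.

(1) Since $t+s=\tr x\ne0$ on the support of $\phi$, we may assume that $\phi$ is supported in one of the sets (J1), (J2). In the first case the phase is $\alpha t+\beta tQ(w)$. Hence $R_e\phi$ is a Schwartz function of $\alpha$ with values in $\sigma(\chi_1)$, and
\[
R_e\phi(\alpha,\infty)=\gamma(Q)\int\phi(te)\chi_1(t)^{-1}|t|^m\psi(\alpha t)\,d^\times t.
\]
Fourier inversion gives $\Lambda(R_e\phi)=\gamma(Q)\phi(e)$. In the second case the phase is $\beta s+\alpha sQ(w)$. Hence $R_e\phi$ is a Schwartz function of $\beta$ with values in $\sigma(\chi_0)$, and $\Lambda(R_e\phi)=0=\phi(e)$. Smoothness in $e$ follows from $G$-equivariance.

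(2) By (J5) we may take $x=e$. The tangent space of $C$ at $y$ contains $\J\circ y$, so the critical points of $\langle\cdot,e\rangle$ satisfy $y\circ e=0$. Each of them lies in the chart at some $e'\in X\cap\J_0$. In that chart $\langle\cdot,e\rangle=tQ(w_1)$, where $w_1$ is the component of $w$ in $W_{ee'}$, and Weil's formula applies. A function supported away from the critical points contributes a Schwartz function.

(3) The derivative of $\det$ at $Z$ in the direction $e$ is $\det Z_0$. So we may take a test function $\vartheta$ supported where $Z_0$ is invertible. Write $\hat\vartheta(x)=\int\vartheta(Z)\psi(\langle x,Z\rangle)\,dZ$. Weil's formula in the variable $w$, together with (J3), \eqref{index} and \eqref{kappa}, gives
\[
\int_C\hat\vartheta\,\kappa\,d\nu=\int\chi_0(t)\int\vartheta(Z)\chi_0(\det Z_0)^{-1}\psi\Big(t\,\frac{\det Z}{\det Z_0}\Big)\,dZ\,d^\times t.
\]
After the integration over $Z_1$ this converges absolutely, and we may replace $t$ by $t\det Z_0$.
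\end{proof}

\subsection{Orbital integrals}
Let $\Phi,\Phi'\in C_c^\infty(X)$. Choose $\phi\in\D$ extending $\Phi$, and put
\begin{equation}\label{defu}
u=u(\phi,\Phi')=\int_X\kappa(e)\overline{\Phi'(e)}\,R_e\phi\ de\ \in\V .
\end{equation}
The function $R_e\phi$ is the Fourier transform of the push-forward of $\phi\nu$ under $x\mapsto(t,s)$. Therefore $f_u$ is the density of the push-forward of $\Phi(x)\overline{\Phi'(e)}\kappa(e)\,dx\,de$ under $\xi$. We denote it by $f_{\Phi,\Phi'}$.

\section{Local transfer}\label{sec:local}

\subsection{The action of $\GL_2$}
The group $\GL_2(F)$ acts on generically defined functions on $\J$ by
\[
(g\Psi)(Z)=|\det g|^{m/2}\chi_0\big(\det(g_{11}+g_{21}Z)\big)^{-1}\,\Psi\big((g_{12}+g_{22}Z)(g_{11}+g_{21}Z)^{-1}\big).
\]
This action commutes with $G$. On the plane $Fe+F(1-e)$ it restricts to the action on $\V$.

\begin{proposition}\label{rep}
There is a unitary representation of $\GL_2(F)$ on $L^2(C)$ such that, for $\phi\in\D$, each $g\phi$ is continuous and integrable, with Fourier transform $g\hat\phi$. On the span $\Omega$ of these functions we have $\phi(e)=\kappa(e)\Lambda(R_e\phi)$.
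\end{proposition}

\begin{proof}
The Borel subgroup preserves $\D$ and acts unitarily: the center acts by $\omega$, and
\[
n(b)\phi=\psi(b\tr)\phi,\qquad a(y)\phi(x)=\omega(y)|y|^{m/2}\phi(yx).
\]
For $\phi\in\D$ and $x\in C$ define
\begin{equation}\label{weyl}
\w\phi(x)=\kappa(x)\int^*f_x(a)\psi(-a)\,da,\qquad f_x(a)=\chi_0(a)^{-1}\hat\phi(-x/a).
\end{equation}
By Lemma \ref{gauss}(2) we have $f_x\in\sigma(\chi_0)$, and $f_{\lambda x}(a)=\chi_0(\lambda)^{-1}f_x(a/\lambda)$. Since $C/F^\times$ is compact,
\[
\|f_x-f_x(\cdot+a_0)\|_{L^1}\ll\|x\|^{1-m_0}\log(2+\|x\|^{-1}).
\]
The function $\w\phi$ is continuous, obeys the same bound, and decays rapidly at infinity. The measure $\nu$ is homogeneous of degree $m\geq2m_0$, so $\w\phi\in L^1\cap L^2$. For every $\phi'$ with the same bound and decay, Fubini's theorem gives
\begin{equation}\label{adj}
\int_C\w\phi\cdot\phi'\,d\nu=\int^*\chi_0(a)^{-1}\Big(\int_C\phi(y)\,\widehat{\kappa\phi'}(-y/a)\,d\nu(y)\Big)\psi(-a)\,da .
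\end{equation}

Take $\phi'=\hat\vartheta|_C$, where $\vartheta\in C_c^\infty(\J)$ is supported on invertible elements. By (J4), $\det$ is submersive at each $Z-y/a$ with $Z$ invertible. Lemma \ref{gauss}(3) and the homogeneity of $\mathcal K$ give
\[
\chi_0(a)^{-1}\widehat{\kappa\phi'}(-y/a)=\int\vartheta(Z)\chi_0(\det Z)^{-1}\mathcal K\big(a-\langle Z^{-1},y\rangle\big)\,dZ.
\]
The map $Z\mapsto\langle Z^{-1},y\rangle$ is submersive. So, after integration against $\phi$, this is the convolution of $\mathcal K$ with a function in $C_c^\infty(F)$. The Fourier transform of $\mathcal K$ equals $1$ at $1$. Hence \eqref{adj} equals $\int\vartheta(Z)\chi_0(\det Z)^{-1}\hat\phi(-Z^{-1})\,dZ$, which says that $\widehat{\w\phi}=\w\hat\phi$.

By the Bruhat decomposition, every $g\hat\phi$ is now the Fourier transform of an integrable function. This defines a representation on $\Omega$, and $R_e:\Omega\to\V$ is equivariant. The formula $\phi(e)=\kappa(e)\Lambda(R_e\phi)$ holds on $\D$ by Lemma \ref{gauss}(1), and on $N\w\D$ by \eqref{weyl}. So it holds on $\Omega$. Applying it to $\w\phi$ and its translates by the torus shows that \eqref{weyl} is valid for all $\phi\in\Omega$ and $x\in F^\times X$.

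Multiplication by $\kappa$ commutes with $\SL_2(F)$. This needs proof only when $\omega\ne1$. In that case the two level sets of $\kappa$ are the images of the maps $v\mapsto\lambda vv^*$ on a Hermitian space, and $\nu$ is the image of a Haar measure. Weil's formula shows that $\w$ acts on each piece by a Fourier transform in $v$.

Finally, let $\phi\in\D$ and $\phi'\in\Omega$, and apply \eqref{adj} to $\overline{\phi'}$. We may interchange the two integrals, since $R_e(\kappa^{-1}\phi')$ depends continuously on $e$. By \eqref{weyl}, the complex conjugate of the integral over $a$ is
\[
\eta(-1)\kappa(y)^{-1}\w(\kappa^{-1}\phi')(y)=\omega(-1)\,\w\phi'(y)=\w^{-1}\phi'(y).
\]
Thus $\langle g\phi,\phi'\rangle=\langle\phi,g^{-1}\phi'\rangle$ for $g=\w$, and hence for all $g$. So the action on $\Omega$ is unitary. It extends to $L^2(C)$. It is continuous on the open Bruhat cell, and therefore everywhere.
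\end{proof}

In particular, for $u$ as in \eqref{defu},
\begin{equation}\label{Wu}
\W_u(g)=\int_X(g\phi)(e)\overline{\Phi'(e)}\,de.
\end{equation}

\subsection{Local periods}
For $u\in\V$ we have
\begin{equation}\label{decay}
\W_u(a(y))=\eta(y)|y|^{s_2+\frac12}\int^* u(\alpha,\infty)\psi(-y\alpha)\,d\alpha\ll_{\epsilon,A}|y|^{s_2+\frac12-\epsilon}(1+|y|)^{-A}.
\end{equation}
As $s_2\geq\frac12$, the function $\W_u$ lies in the Harish-Chandra Schwartz space of the Whittaker model.

Realize a generic unitary $\pi$ in its Whittaker model, with squared norm $\int|\W(a(y))|^2d^\times y$. Its exponents are less than $\frac12$ in absolute value. So $\int_{N\backslash\PGL_2}\W_u\overline{\W}$ converges absolutely for $\W\in\pi$, and equals $\langle\W_{u,\pi},\W\rangle$ for a unique smooth vector $\W_{u,\pi}$. Define
\[
I_\pi(u)=\W_{u,\pi}(1),\qquad J_\pi(\Phi,\Phi')=I_\pi\big(u(\phi,\Phi')\big).
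\]
As a distribution in $\phi$ this is $(N,\psi)$-equivariant, so it depends only on $\Phi=\phi|_X$. It is $G$-invariant.

\begin{proposition}\label{planch}
There is a projection-valued measure $P_X$ on $L^2(X)$, commuting with $G$, such that
\[
\langle P_X(B)\Phi,\Phi'\rangle=\int_BJ_\pi(\Phi,\Phi')\,d\mu(\pi)
\]
for every Borel subset $B$ of the unitary dual of $\GL_2(F)$. Thus Theorem \ref{main}(1) holds.
\end{proposition}

\begin{proof}
Identify $L^2(C)$ with $L^2(F^\times)\hat\otimes L^2(X)$ by $(\varrho\otimes\Phi)(\lambda x)=\omega(\lambda)|\lambda|^{-m/2}\varrho(\lambda)\Phi(x)$. The mirabolic subgroup acts on the first factor by the irreducible Kirillov representation. The central spectral projections of $\GL_2(F)$ therefore have the form $1\otimes P_X(B)$.

Let $\phi=\varrho\otimes\Phi\in\D$ and $u=u(\phi,\Phi')$. Then $\W_{u,\pi}(a(y))=\varrho(y)J_\pi(\Phi,\Phi')$. The Whittaker--Plancherel theorem (\cite[\S6.3]{SV}, \cite[\S2.14]{BP}) says that $\W_u=\int\W_{u,\pi}\,d\mu(\pi)$, with absolute and locally uniform convergence. With \eqref{Wu} we get, for $\varrho'\in C_c^\infty(F^\times)$,
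\[
\langle g\phi,\varrho'\otimes\Phi'\rangle=\int\W_u(a(y)g)\overline{\varrho'(y)}\,d^\times y=\int\langle\pi(g)\varrho,\varrho'\rangle J_\pi(\Phi,\Phi')\,d\mu(\pi).
\]
An equality between matrix coefficients of two unitary representations persists when the spectral projection of $B$ is inserted in both. Insert it, and take $g=1$.
\end{proof}

\subsection{Unramified calculation}\label{ssunr}
Call a place \emph{good} if it is finite, its residue characteristic is large, $\psi$ is unramified there, and all our data have good reduction. Almost every place is good, and we now work at one. Let $K=G(\oo)$ and $X_n=\{x\in X:\|x\|=q^n\}$, and let $\Phi^0=1_{X_0}$. Note that $\kappa=1$ on $X_0=X(\oo)$.

The variety $X_\emptyset$ is the orbit of highest weight vectors in the trace zero part of $\J$. The highest weight is primitive, so the stabilizers are connected. The set $\varpi^nX_n$ consists of the $\oo$-points of the smooth scheme $\{x\in C:\tr x=\varpi^n\}$, whose special fiber is $X$ or $X_\emptyset$. By the theorems of Lang and Hensel, each $X_n$ is a single $K$-orbit, and so is $X_\emptyset(\oo)$. The latter spans the trace zero part of $\J(\oo)$. Hence
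\begin{equation}\label{span}
\text{for each $x\in X_n$ there is $y\in X_\emptyset(\oo)$ with $|\langle x,y\rangle|=q^n$.}
\end{equation}

Let $I(z)$ be the space of smooth functions on $X_\emptyset$ that are homogeneous of degree $|\cdot|^{-s_1}z^{\val}$. The invariant measure on $X_\emptyset$ has degree $2s_1$. So $I(z)$ is a normalized induction from the stabilizer of a highest weight line, a parabolic conjugate to its opposite. For $h\in\mathcal H(G,K)$, let $\hat h(z)$ be the eigenvalue of $h$ on $I(z)^K$. It is invariant under $z\mapsto z^{-1}$. Multiplication by $\kappa$ shows that it is also invariant under $z\mapsto\omega(\varpi)z$.

We may thus view $\hat h$ as an element of the spherical Hecke algebra of $G^*$, with Satake parameters $z,\ \omega(\varpi)z^{-1}$. We identify that algebra with the unramified component of the Bernstein center. Let $u^0\in\V$ be the spherical vector whose value on pairs of primitive vectors is $\Vol(X_0)L(m_0,\eta)$.

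\begin{proposition}\label{FL}
\begin{enumerate}
\item The image of $h\mapsto\hat h$ is $\CC[z+z^{-1}]$ if $\omega=1$, and $\CC[z^2+z^{-2}]$ otherwise. The action of $h$ on $C_c^\infty(X)^K$ depends only on $\hat h$.
\item We have $f_{h\star\Phi^0,\Phi^0}=f_{\hat h\cdot u^0}$.
\item For $\pi$ unramified, generic and unitary,
\begin{equation}\label{unr}
J_\pi(\Phi^0,\Phi^0)=\Delta\,\frac{L(s_1,\pi)L(s_2,\pi\otimes\eta)}{L(1,\pi,\Ad)},\qquad\Delta=\frac{L(m_0,\eta)}{L(m_1,\eta^{r-1})L(m,\eta^r)}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
If $\omega=1$, then $G$ has a nontrivial $F$-cocharacter $\check\lambda$ with weights $0,\pm1$ on $\J$. Take a minuscule one in types $A$ and $B$, and the coroot of the highest root otherwise. For $h=1_{K\check\lambda(\varpi)K}$, the Laurent polynomial $\hat h$ has degree exactly one. If $\omega\neq1$, the coroot of the highest root gives degree two. This determines the image.

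The representation $\Omega$ is smooth: each $\phi\in\D$ is fixed by an open subgroup of the Borel, and $\w\phi$ has bounded support. Restriction to $X$ identifies $\Omega_{N,\psi}$ with $C_c^\infty(X)$. So the Bernstein center of $G^*$ acts on $C_c^\infty(X)$, commuting with $G$. We claim that
\begin{equation}\label{hecke}
h\star\Phi=\hat h\cdot\Phi\qquad\text{for }\Phi\in C_c^\infty(X)^K.
\end{equation}

For $y\in X_\emptyset$ put $\hat\Phi(y)=\int_X\Phi(x)\psi(\langle x,y\rangle)\,dx$. This transform is $G$-equivariant, and it is injective on $K$-invariants. Indeed, if $X_n$ is the last orbit in the support of $\Phi$, and $y\in X_\emptyset(\oo)$, then by \eqref{span} the push-forward of $\Phi\,dx$ under $\langle\cdot,y\rangle$ has nonzero mass on $\varpi^{-n}\oo^\times$.

For $\phi\in\Omega$ let $\mathcal F_y(g)=(g\hat\phi)(y)$. Since $y^2=0$, this function is left invariant under the lower unipotent subgroup. Moreover,
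\[
\mathcal F_y\big(\operatorname{diag}(1,b)g\big)=|b|^{s_1+\frac12}\mathcal F_{by}(g),\qquad \int\mathcal F_y(n(\alpha))\psi(-\alpha)\,d\alpha=\widehat{\phi|_X}(y),
\]
where the integral is over a large compact subgroup. On functions invariant under the lower unipotent subgroup, the Bernstein center acts through the normalized left action of the torus. Hence $\hat h$ acts on $\hat\Phi$ by the combination of dilations whose eigenvalue on $I(z)$ is $\hat h(z)$. This is also how $h$ acts on $C^\infty(X_\emptyset)^K$, and \eqref{hecke} follows.

This proves (1). The map $\phi\mapsto u(\phi,\Phi^0)$ is equivariant, so it also reduces (2) to the case $h=1_K$. Let $\delta_i$ be the density of the values of a unimodular form on $\oo^{2m_i}$ with discriminant character $\chi_i|\cdot|^{-m_i}$. It is the Fourier transform of the standard spherical vector of $\sigma(\chi_i)$. It is supported in $\oo$, and
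\begin{equation}\label{dens}
\delta_i(\varpi^n\oo^\times)=(1-\chi_i(\varpi))\sum_{j=0}^n(q\chi_i(\varpi))^j .
\end{equation}
Fix $e\in X_0$, and push $\Phi^0dx$ forward by $\xi$. By (J1), the density is $\delta_1(1-\xi)$ when $\xi$ is a unit. By (J2), it is a constant multiple of $\delta_0(\xi)$ when $1-\xi$ is a unit. Comparing on the overlap, we find that it equals $L(m_0,\eta)\delta_0(\xi)\delta_1(1-\xi)$. This proves (2). Integrating over $\xi$ gives $\Vol(X_0)=L(m_0,\eta)/L(m,\omega)$.

By \eqref{decay} and \eqref{dens},
\begin{equation}\label{W0}
q^{n/2}\W_{u^0}(a(\varpi^n))=\Vol(X_0)\sum_{i+j=n}q^{-is_1}\big(\eta(\varpi)q^{-s_2}\big)^j .
\end{equation}
The spherical Whittaker function $\W^0$ of $\pi$ with $\W^0(1)=1$ has squared norm $L(1,\pi,\Ad)/\zeta(2)$, and $\PGL_2(\oo)$ has volume $\zeta(2)^{-1}$. Therefore
\[
I_\pi(u^0)=\frac1{L(1,\pi,\Ad)}\sum_{n\geq0}q^n\,\W_{u^0}(a(\varpi^n))\,\overline{\W^0(a(\varpi^n))}.
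\]
By Cauchy's identity, the sum is $\Vol(X_0)L(s_1,\tilde\pi)L(s_2,\tilde\pi\otimes\eta)/L(m_1,\eta^{r-1})$. Either $\tilde\pi=\pi$, or else $\tilde\pi=\pi\otimes\eta$ and $s_1=s_2$. This proves (3).
\end{proof}

\section{Comparison of the trace formulas}\label{sec:global}

Let $\Phi=\otimes\Phi_v$ and $\Phi'=\otimes\Phi'_v$, with $\Phi'$ supported in $X(k)G(\A)$. Let $S$ be a finite set outside of which all places are good and $\Phi_v=\Phi'_v=\Phi^0$. Write $\mathcal H^S$ for the spherical Hecke algebra of $G$ away from $S$, and $f_v=f_{\Phi_v,\Phi'_v}$.

\subsection{The relative trace formula}
Put $\RTF(\Phi,\Phi')=\int_{[G]}\Sigma\Phi\,\overline{\Sigma\Phi'}$, when this converges. The integrand is a sum over pairs $(x,e)$, in which only finitely many values of $\xi$ occur.

\begin{lemma}\label{geom}
For $\xi\ne0,1$, the contribution of the pairs with invariant $\xi$ converges absolutely and equals $\tau(M)\prod'_vf_v(\xi)$.
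\end{lemma}

\begin{proof}
The stabilizer $H$ of a point $e\in X(k)$ is unitary, special orthogonal, or simply connected. It satisfies the Hasse principle \cite[Chapter 6]{PR}. So distinct rational orbits on $X$ lie in distinct adelic orbits.

Fix $e$. By (J1), the points $x$ with invariant $\xi$ form the quadric $Q(w)=(1-\xi)/\xi$ in $W_e$. It is homogeneous under $H$, and its stabilizers are forms of $M$. By Hasse--Minkowski, it has a rational point if it has an adelic one. Its $H(k)$-orbits correspond bijectively to its $H(\A)$-orbits. In types $A$ and $B$ this follows from Witt's theorem. In the other types $H$ and $M$ are simply connected, so their first cohomology sets, both rational and adelic, are the products of those at the real places.

Each rational orbit contributes $\tau(M)$ times the integral over its adelic orbit; for the values of $\tau(M)$ see \cite{Ko}. Now sum over the orbits of $e$. The factor $\prod_v\kappa_v(e)$ that is built into $\prod_v f_v$ equals $1$ on $X(k)G(\A)$, by Weil's product formula.
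\end{proof}

\subsection{The Kuznetsov formula}
Let $u=\otimes u_v$, where $u_v=u(\phi_v,\Phi'_v)$ for $v\in S$, and $u_v=u^0$ otherwise. The product of the constants in the $u^0$ is read as a partial $L$-value. By \eqref{hyp} it is finite and nonzero.

Replace $\chi_i$ by $\chi_i|\cdot|^{t_i}$ and $m$ by $m+t_0+t_1$, and extend $u$ to a holomorphic section $u_t$. Put
\[
E(u_t,g)=\sum_{v_0,v_1\in\mathbb P^1(k)}(gu_t)(v_0,v_1),\qquad\KTF(u_t)=\int_{[N]}E(u_t,n)\psi^{-1}(n)\,dn .
\]
The function $E$ is the restriction to the diagonal of an Eisenstein series on $\GL_2\times\GL_2$. It continues meromorphically in $t$, continuously in the smooth section \cite{La}.

For $\Re t_1\gg\Re t_0\gg0$, the Fourier expansion of the first factor gives
\begin{equation}\label{poincare}
E(u_t,g)=\sum_{\gamma\in N(k)\backslash\PGL_2(k)}\W_{u_t}(\gamma g)+(\text{two Eisenstein series}).
\end{equation}
So $\KTF$ is the Kuznetsov formula with test function $\W_{u_t}$. The Eisenstein series play the role of the irregular term $\tilde O_0$ of \cite{Sa}. In this range the definitions give, with $\hat f(b)=\int f(\xi)\psi(b\xi)\,d\xi$,
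\[
\int\W_u\big(a(y)\w n(x)\big)\psi(-x)\,dx=|y|^{m/2}\int\chi_0(a)^{-1}\hat f_u(-y/a)\psi(-a)\,da.
\]
The transfer of orbital integrals is thus a composition of two Fourier transforms and an inversion, as in \cite{Sa,Sa2}.

\begin{theorem}\label{compare}
Suppose that at some finite place $v_1\in S$, the support of $\Phi_{v_1}\otimes\Phi'_{v_1}$ consists of regular pairs. After changing $u_{v_1}$ within its class in $\V_{N,\psi}$, we can choose $u_t$ so that $E(u_t)$ is holomorphic at $t=0$. Its value there satisfies
\[
\RTF(h\star\Phi,\Phi')=\tau(M)\KTF(\hat h\cdot u)\qquad\text{for all }h\in\mathcal H^S.
\]
\end{theorem}

\begin{proof}
The function $f_{v_1}$ has compact support in $F\smallsetminus\{0,1\}$. So we may choose $u_{v_1}$ with $p_{u_{v_1}}\in C_c^\infty(F^\times\times F^\times)$. Then $u_{v_1}(\alpha,\beta)$ has compact support in $F^2$, and its integral in each variable vanishes. Keep this function fixed as $t$ varies.

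Both parts of the constant term of each Eisenstein factor then vanish at the identity. The only possible pole of a factor at $t_i=0$ occurs when $\chi_i=|\cdot|^2$. Its residue is a constant function, so it is zero.

For $\xi\in k^\times$, the $\xi$-th Fourier coefficient of each factor is the regularized product of local Jacquet integrals. Multiplying the two Fourier expansions gives
\[
\KTF(u)=\sum_{\xi\neq0,1}\rprod_vp_{u_v}(\xi,1-\xi)=\sum_{\xi\neq0,1}\rprod_vf_{u_v}(\xi).
\]
The same holds for $\hat h\cdot u$. Now apply Proposition \ref{FL}(2) and Lemma \ref{geom}.
\end{proof}

\part{Spectral analysis}

\section{The main theorem of spectral decomposition}

\subsection{Two auxiliary results}\label{ssresults}
Call a good place \emph{split} if $\eta_v=1$. There $G$ and $H$ are split, and $G_v$ is transitive on $X_v$. The next two statements are proved in Section \ref{sec:completion}.

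\begin{proposition}\label{L2}
Unless $G$ is the quasi-split $\PU_3$, we have $\Sigma\Phi\in L^2([G])$. For the quasi-split $\PU_3$, we have $\Sigma(h\star\Phi)\in L^2([G])$ whenever $h$ is a Hecke operator at a split place outside $S$ with $\hat h(1)=0$.
\end{proposition}

For the quasi-split $\PU_3$ and non-exceptional $z$, choose such an $h$ with $\hat h(z)\neq0$, and put $\pr_z\Sigma\Phi=\hat h(z)^{-1}\pr_z\Sigma(h\star\Phi)$. This is independent of $h$. It has the same pairing as $\Sigma\Phi$ with the automorphic forms in $L^2_z$.

\begin{proposition}\label{singular}
At a split place, let $D$ be a $G$-invariant distribution on $X\times X$ supported on $\xi\in\{0,1\}$. Suppose that $h\mapsto D(h\star\Phi^0\otimes\Phi^0)$ is given by a compactly supported complex measure in the real variable $z+z^{-1}$. Then this measure has no atom with $z\notin q^{\Z/2}$.
\end{proposition}

\subsection{Proof of Theorem \ref{main} for the first family}
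We show that for every non-exceptional $z$,
\begin{equation}\label{polar}
\langle\pr_z\Sigma\Phi,\pr_z\Sigma\Phi'\rangle=\frac{\tau(M)}2\sum_{\pi\mapsto z}\rprod_vJ_{\pi_v}(\Phi_v,\Phi'_v).
\end{equation}

\emph{Step 1: reduction to \eqref{polar}.} Suppose that a cuspidal $\pi$ had an exceptional parameter. We have $q_v^{-1/4}\le|z_v|\le q_v^{1/4}$ by \cite{GJ}, so $z_v=1$ at almost all split places. Then $L^S(s,\pi)L^S(s,\pi\otimes\eta)$ has a pole at $s=1$, since its product over the inert places converges absolutely there. This is impossible.

By Proposition \ref{FL}(1), the Hecke eigenvalues for $G$ determine $\pi_v$ up to a twist by $\omega_v$. If $\omega=1$, they determine $\pi$ by strong multiplicity one. Otherwise they determine its quadratic base change, and hence the set $\{\pi,\pi\otimes\eta\}$. So \eqref{polar} and \eqref{unr} give part (2).

If a discrete representation pairs nontrivially with some $\Sigma\Phi$, then its Hecke character outside $S$ factors through $h\mapsto\hat h$, again by Proposition \ref{FL}(1). It therefore lies in some $L^2_z$. Part (3) is the case of \eqref{polar} with an empty sum.

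\emph{Step 2: regular support.} Assume the hypothesis of Theorem \ref{compare}. Choose a split place $v_2\notin S$ with $z_{v_2}\notin q_{v_2}^{\Z/2}$. Choose $h_0$ at $v_2$ so that $\hat h_0$ has real coefficients, is nonzero at $z_{v_2}$, and vanishes at $1$, $q_{v_2}^{s_i}$ and $q_{v_2}^{1-s_i}$ for $i=1,2$.

On a Siegel domain, $E(u)$ differs by a rapidly decaying function from the product of the constant terms of its two factors. That product is a sum of vectors in four principal series, whose parameters at $v_2$ are $q_{v_2}^{s_i}$ and $q_{v_2}^{1-s_i}$. Hence $\hat h_0\cdot E(u)$ decays rapidly, together with its derivatives. For $h\in\mathcal H^S$, Theorem \ref{compare} gives
\[
\big\langle h\star\Sigma(h_0\star\Phi),\Sigma(h_0\star\Phi')\big\rangle=\tau(M)\int_{[N]}\big(\hat h\hat h_0^2\cdot E(u)\big)(n)\,\psi^{-1}(n)\,dn .
\]
By Proposition \ref{L2} and the spectral theorem, the left side is the integral of $\hat h$ against a finite measure. So is the right side, because a Fourier coefficient is bounded by a Sobolev norm, and Hecke operators commute with derivatives. Both measures live on a compact set on which the generators in Proposition \ref{FL}(1) are real. By Stone--Weierstrass they are equal.

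Compare the masses of the point $(z_v)_{v\notin S}$. By Langlands' spectral decomposition, the continuous spectrum contributes no atom on either side. Characters of $\GL_2$ have no nontrivial Fourier coefficient. Let $\varphi$ be a cusp form in $\pi$, with Whittaker function $\prod_v\W_v$. Unfolding \eqref{poincare} and continuing to $t=0$, we get the first of the formulas
\[
\langle E(u),\varphi\rangle=\rprod_v\int_{N\backslash\PGL_2}\W_{u_v}\overline{\W_v},\qquad\|\varphi\|^2=2\rprod_v\int|\W_v(a(y))|^2d^\times y.
\]
The second is the Rankin--Selberg formula for the norm (\cite[Theorem 4.1]{LM}, \cite[\S7.3]{Sa}). So the Fourier coefficient of the $\pi$-component of $E(u)$ is $\frac12\prod'_vI_{\pi_v}(u_v)$.

Cancel $\hat h_0(z)^2$. We obtain \eqref{polar} with $L^2_z$ replaced by the joint eigenspace of $\mathcal H^S$, and with the sum restricted to those $\pi$ that match $z$ everywhere outside $S$. As $S$ grows, these eigenspaces increase, and their union is dense in $L^2_z$. This proves \eqref{polar} in the case of regular support.

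\emph{Step 3: arbitrary support.} Enlarge $S$ so that the representations $\pi\mapsto z$, of which there are at most two, match $z$ outside $S$. Take a split place $v_1\notin S$ with $z_{v_1}\notin q_{v_1}^{\Z/2}$. Fix all components of $\Phi,\Phi'$ except those at $v_1$. The difference of the two sides of \eqref{polar} is then an invariant distribution $D$ on $X_{v_1}\times X_{v_1}$. By Step 2 it is supported on $\xi\in\{0,1\}$.

The functional $h\mapsto D(h\star\Phi^0\otimes\Phi^0)$ is a spectral measure minus a point mass at $z_{v_1}$. By Proposition \ref{singular} it has no mass at $z_{v_1}$. So \eqref{polar} holds for our $\Phi,\Phi'$, with $L^2_z$ replaced by its subspace of $K_{v_1}$-fixed vectors with eigenvalue $z_{v_1}$.

There are infinitely many choices of $v_1$. The $K$-finite vectors of each irreducible constituent of $L^2_z$ lie in almost all of these subspaces. The corresponding projections therefore converge strongly to $\pr_z$, and \eqref{polar} follows. \qed

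\subsection{An example}
The following numerical check of the constant is not used in any proof. Let $G$ be the definite $F_4$ over $\mathbb Q$. Take $\Phi_\infty=1$, and $\Phi_p=\Phi^0$ for all $p$. There are two classes of integral structures, of masses $\frac{91}{691}$ and $\frac{600}{691}$, and they contain $3$ and $0$ primitive idempotents \cite{EG}. The component of $\Sigma\Phi$ orthogonal to the constants therefore has squared norm
\[
\frac{9\cdot91\cdot600}{691^2}=1.02915\ldots
\]
Let $\pi$ correspond to Ramanujan's form of weight $12$. The space $X(\mathbb R)$ has volume $0.365119$, and $\pi_\infty$ has formal degree $0.278633$. We have $L(\frac52,\pi)\approx0.930707$, $L(\frac{11}2,\pi)\approx0.989433$ and $L(1,\pi,\Ad)\approx0.631793$. The right side of \eqref{formula} is
\[
\frac12\cdot\frac{\zeta(4)}{\zeta(8)\zeta(12)}\cdot\frac{0.930707\cdot0.989433}{0.631793}\cdot\frac{0.365119}{0.278633}\approx1.02915 .
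\]

\section{Completion of proofs}\label{sec:completion}

\subsection{Convergence}
\begin{proof}[Proof of Proposition \ref{L2}]
We may assume $\Phi\geq0$ for the first assertion. In $\|\Sigma\Phi\|^2$ the regular terms are finite, by Lemma \ref{geom}. Only finitely many rational orbits of points $e$, or of orthogonal pairs $(e,e')$, meet the $G(\A)$-saturation of a compact set. By (J1) and (J2), the terms with $\xi=1$ and $\xi=0$ are bounded by finitely many theta integrals
\[
\int_{[H']}\sum_{w\in W'(k)}\varphi(wh)\,dh,\qquad(H',W')=(G_e,W_e)\ \text{ or }\ (G_{e,e'},W_{ee'}),
\]
with $\varphi$ of compact support. Only the null vectors $w$ are needed. By \eqref{hyp}, $[H']$ has finite volume. This settles the case of anisotropic $W'$, which includes $W_{ee'}$ in types $A$ and $C$.

We use Weil's criterion \cite{We2}, which comes from integrating over a Siegel domain. The integral converges if, for every $a\ne0$ in the real Lie algebra of a maximal split torus of $H'$, the sum of the positive eigenvalues of $a$ on $W'$ is less than the sum of those on $\operatorname{Lie}H'$.

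Suppose $H'$ is classical, and $W'$ has dimension $l$ over its division algebra. It suffices to test $a=(1^i,0,\dots,0)$, where $i$ is at most the Witt index. The condition is $l-i>2$ for orthogonal groups, $l-i>1$ for unitary groups, and $l-i>\frac12$ for quaternionic ones. Under \eqref{hyp} it fails only for an isotropic Hermitian plane, that is, for the quasi-split $\PU_3$. The orthogonal case includes $(\Spin_8,W_{ee'})$ in type $F_4$. For the two remaining pairs, with $a\neq0$ dominant in the split form, we have
\[
\SL_3:\ \ \sum|a_i|<2(a_1-a_3);\qquad\Spin_9:\ \ \frac14\sum_\pm|\pm a_1\pm\dots\pm a_4|\leq4\|a\|_2<7a_1+5a_2+3a_3+a_4 .
\]

Now let $G$ be the quasi-split $\PU_3$. Let $y\in X_\emptyset(k)$, and let $B$ be the Borel subgroup fixing its line, with unipotent radical $U$. For $g$ high in the cusp, $yg$ has small height. Since $\langle x,y\rangle=\langle xg,yg\rangle$, the product formula shows that $\Phi(xg)\ne0$ implies $\langle x,y\rangle=0$. The points $x\in X$ orthogonal to $y$ form a torsor under $U/[U,U]$. By Poisson summation, $\Sigma\Phi(g)$ is the integral of $\Phi(xg)$ over this torsor, plus a rapidly decaying function. The modulus of $B$ on $U/[U,U]$ is $\delta_B^{1/2}$. So the integral lies in the principal series with all $z_v=1$, and $h$ kills it. This description also shows that $\Sigma\Phi$ is integrable against square-integrable automorphic forms.
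\end{proof}

\subsection{Distributions on the singular fibers}
\begin{proof}[Proof of Proposition \ref{singular}]
Put $\theta=z+z^{-1}$ and $U_n=z^n+z^{n-2}+\dots+z^{-n}$, so that $\theta U_n=U_{n+1}+U_{n-1}$. These act on $\mathcal M=C_c^\infty(X)^K$. Call a nonzero $p\in\CC[\theta]$ \emph{admissible} if all its roots have $z\in q^{\Z/2}$. Call a functional $\ell$ on $\mathcal M$ \emph{elementary} if, for some admissible $p$, we have $\ell(pU_n\Phi^0)=0$ for all large $n$. The elementary functionals form a $\CC[\theta]$-module. If $p$ is admissible and $\ell\circ p$ is elementary, then so is $\ell$.

It suffices to prove that $\ell=D(\cdot\otimes\Phi^0)$ is elementary. For then $p$ times the given measure has the same moments as a polynomial multiple of the Sato--Tate measure, and so it has no atoms.

Call a sequence \emph{special} if for large $n$ it is a linear combination of terms $n^iq^{jn/2}$, with $i\geq0$ and $j\in\Z$. If $\ell(U_n\Phi^0)$ is special, then $\ell$ is elementary. We exhibit two classes of elementary functionals.

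(a) \emph{The coefficients of the germs of $f_{\Phi,\Phi^0}$ at $0$ and $1$.} These germs have the form $A+B|\xi|^{m_0-1}$ and $A'+B'|1-\xi|^{m_1-1}$, with a logarithm in place of the power when $m_i=1$. The usual coset representatives for Hecke operators show that $U_nu^0=q^{n/2}a(\varpi^n)u^0$ in $\V_{N,\psi}$. By Proposition \ref{FL}(2), $f_{U_n\Phi^0,\Phi^0}$ is therefore a constant times
\[
q^{n(m-3)/2}\,\delta_0(\varpi^n\xi)\,\delta_1(\varpi^n(1-\xi)).
\]
By \eqref{dens}, its four germ coefficients are special sequences.

(b) \emph{The functionals for which $\ell(1_{X_n})$ is special.} The operator $\theta$ is a linear combination of $1$ and $1_{K\check\lambda(\varpi)K}$, so it is tridiagonal in the basis $1_{X_n}$. It is self-adjoint. Its off-diagonal entries are nonzero: given $x$ and $y$ as in \eqref{span}, an element of $K\check\lambda(\varpi)K$ that contracts $y$ moves $x$ into $X_{n+1}$. Hence $\mathcal M=\CC[\theta]\Phi^0$.

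The sequence $\langle U_n\Phi^0,\Phi^0\rangle$ equals \eqref{W0}, which is special. It follows that every functional $\langle\cdot,1_{X_j}\rangle$ is elementary. A point of $\varpi^nX_n$ is congruent modulo $\varpi^n$ to a point of $X_\emptyset(\oo)$. So for large $n$, $\theta$ acts as it does on $X_\emptyset$:
\[
\theta\,1_{X_n}=q^{-s_1}1_{X_{n+1}}+q^{s_1}1_{X_{n-1}}.
\]
If $\ell(1_{X_n})$ is special, then for a suitable admissible $p$ the functional $\ell\circ p$ vanishes on almost all $1_{X_n}$. It is then a combination of the $\langle\cdot,1_{X_j}\rangle$, and so $\ell$ is elementary.

Now fix $e\in X_0$. By Frobenius reciprocity, $D$ corresponds to an $H$-invariant distribution $D_e$ on $X$, and $\ell=\Vol(X_0)D_e$ on $\mathcal M$. We may treat the two fibers separately.

\emph{The fiber $\xi=1$.} It is the null cone $\mathcal N\subset W_e$, embedded by $w\mapsto e+w+w^\flat$. Let $\mathcal N'=\{w:w^\flat=0\}$. For $r=2$ we have $\mathcal N'=\mathcal N$. For $r\geq3$, the set $\mathcal N\smallsetminus\mathcal N'$ is a single $H(F)$-orbit:
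\begin{itemize}
\item in type $A$, it consists of the pairs of a nonzero vector and a nonzero covector annihilating it;
\item in type $C$, it consists of the injections of $F^2$ with isotropic image into a symplectic space;
\item in type $F_4$, it consists of the nonzero null spinors that are not pure. Their stabilizer is $G_2\ltimes\mathbb G_a^7$ \cite{Ig}, which has trivial first cohomology over $F$.
\end{itemize}
The coefficient $A'$ of (a) restricts to a nonzero invariant measure on this orbit. After subtracting a multiple of $A'$, we may assume that $D_e$ lives on $\mathcal N'$.

The nonzero orbits in $\mathcal N'$ are the one or two orbits of highest weight vectors, together with the open orbit of the null cone in type $G_2$. Each contains a vector of weight one for some cocharacter of $H$. Dilation by $\varpi$ therefore preserves each orbit, and multiplies an invariant measure on it by an integral power of $q$. So the invariant distributions on $\mathcal N'$ form a finite-dimensional space, on which the eigenvalues of this dilation lie in $q^\Z$. For $n\geq1$ we have $\mathcal N'\cap X_n=\{w\in\mathcal N':\|w\|=q^n\}$. Hence $D_e$ is of class (b).

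\emph{The fiber $\xi=0$.} For $r=2$, the map $x\mapsto1-x$ reduces us to the previous case. Let $r\geq3$. The group $H(F)$ is transitive on $X\cap\J_0$. By (J2) and Frobenius reciprocity, we need the $G_{e,e'}$-invariant distributions on the null cone of $W_{ee'}$. They form a space of dimension at most two. For $d=4,8$ this holds because there are two orbits. For $d=2$ the cone is $xy=0$, with the hyperbolic action of $F^\times$. A combination of the invariant measures on its two branches extends invariantly only if the poles of the two Tate integrals cancel, and the only other invariant distribution is the delta function. The coefficients $A$ and $B$ are independent invariant distributions on the fiber, so they span the space. Hence $D_e$ is of class (a).
\end{proof}

\section{The second family}\label{sec:second}

Here $X=\{Q=1\}$ in a quadratic space $V$ of dimension $2n\geq6$. Either $G=\SO(V)$, or $V$ is an octonion algebra and $G=\Spin_7$. The group $G$ is transitive on the points of $X$ over every field. The Weil representation of $\SL_2$ on $\mathcal S(V)$ takes the place of Proposition \ref{rep}, as in \cite{MR,GW}. We write $\mathsf m(a)=\operatorname{diag}(a,a^{-1})$, so that $\mathsf m(a)\phi(x)=\eta(a)|a|^n\phi(ax)$, and we give $X$ the measure $dv/dQ$.

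\subsection{Local periods}
For $\phi\in\mathcal S(V)$ extending $\Phi$, define $\W$ by the right side of \eqref{Wu}. At $\mathsf m(a)$ it is $O(|a|^n)$, with rapid decay as $a\to\infty$. Let $J_\pi(\Phi,\Phi')$ be the value at $1$ of its $\pi$-component, normalized by the Whittaker--Plancherel formula of $\SL_2$. The integral defining this component converges for every $\psi$-generic unitary $\pi$.

The space $L^2(F^\times X)$ is the spectral subspace of $N$ that corresponds to the squares. The Borel subgroup acts on it through its two irreducible representations on the even and odd functions in $L^2(F^\times)$. The multiplicity spaces are the two eigenspaces of $-1$ in $L^2(X)$. With these representations in place of the Kirillov representation, the proof of Proposition \ref{planch} gives Theorem \ref{main}(1).

At a good place, let $X_\emptyset$ be the null cone, and define $I(z)$ with $n-1$ in place of $s_1$. The description of the $K$-orbits and \eqref{span} are unchanged, and $G$ has a cocharacter with weights $0,\pm1$ on $V$. For $y\in X_\emptyset$, the function $\mathcal F_y(g)=(g\phi)(y)$ is left $N$-invariant, and $\mathcal F_y(\mathsf m(a)g)=\eta(a)|a|^n\mathcal F_{ay}(g)$. Its Jacquet integral is a constant times $\hat\Phi(\pm y)$. So the proof of \eqref{hecke} applies. It shows that $\mathcal H(G,K)$ acts through a surjection onto the spherical Hecke algebra of $\SL_2$, the one in our definition of $\pi\mapsto z$.

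For $\phi=1_{V(\oo)}$ and $\Phi'=\Phi^0$ we have $\W(\mathsf m(a))=L(n,\eta)^{-1}\eta(a)|a|^n1_\oo(a)$. Summing against the spherical Whittaker function gives
\begin{equation}\label{unr2}
J_\pi(\Phi^0,\Phi^0)=\Delta\,\frac{L(n-1,\pi,\Ad\otimes\eta)}{L(1,\pi,\Ad)},\qquad\Delta=\frac1{L(n,\eta)\zeta(2n-2)} .
\end{equation}

\subsection{Global periods}
Fix $e\in X(k)$. Since $\dim e^\perp>4$, the Siegel--Weil formula for $e^\perp$ holds with absolute convergence \cite{We2}. It gives
\[
\int_{[H]}\sum_{x\in V(k)}(g\phi)(xh)\,dh=\tau(H)\sum_{\gamma\in B(k)\backslash\SL_2(k)}\ \sum_{t\in k}(\gamma g\phi)(te),
\]
where $B$ is the upper triangular subgroup. The same formula holds for $H=G_2$. Indeed, over every field $G_2$ is transitive on the nonzero vectors of $e^\perp$ of a given norm, and the stabilizers have Tamagawa number one. So its theta integral is half of that for $\SO(e^\perp)$, orbit by orbit. In both cases $\tau(H)=\tau(M)$.

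Integrate the $G(\A)$-translates of this identity against $\overline{\Phi'}$, and take the $\psi$-th Fourier coefficient. The left side becomes $\RTF(\Phi,\Phi')$, which therefore converges absolutely. On the right, the terms with $t=0$ give an Eisenstein series, whose parameter is that of the trivial representation of $G$. The other terms give $\tau(M)$ times the Poincar\'e series of $\W$.

The whole right side is built from products of a unary theta series and a convergent Eisenstein series. The product of their constant terms has exponents $|a|^n$ and $|a|^{3-n}$, and the terms with $t=0$ account for the first. So the Poincar\'e series is bounded, together with its derivatives.

We now compare atoms as in Step 2 above; no auxiliary place is needed. The Whittaker period formula for $\SL_2$ \cite[\S\S3--4]{LM} says that a $\psi$-generic cuspidal $\pi$ contributes $|S_\pi|^{-1}\prod'_vJ_{\pi_v}(\Phi_v,\Phi'_v)$ to the Fourier coefficient of the Poincar\'e series. Such a $\pi$ is determined by its Hecke eigenvalues and has multiplicity one \cite{Ra}. The only other atom is at the parameter of the trivial representation. This proves parts (2) and (3), and completes the proof of Theorem \ref{main}. \qed

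\end{document}
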